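\documentclass[jmp]{revtex4-1}

\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hyperfootnotes=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sq}{\mathrm{Sq}^1}

\begin{document}

\title{Is every four-dimensional Quantum Cellular Automaton (QCA) a product of Quantum Lattice Gas Automata (QLGA)?}
\author{Claude}
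\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum lattice gas automata (QLGA) are the quantum cellular automata (QCA) whose time step is a propagation followed by a collision. Shakeel and Love characterized them by a local condition and left open the classification of all other QCA. The basic question in that classification is whether every QCA can be assembled from finitely many propagation steps and layers of local gates, with ancillas allowed. The answer is yes in one and two dimensions, and was recently shown to be no in three. In four dimensions a counterexample associated with the Stiefel--Whitney number $w_2w_3$ has been conjectured. We construct a translation-invariant QCA of qubits on $\Z^4$, modelled on this invariant, and prove that it is not a product of shifts and finite-depth circuits, whatever finite-dimensional ancillas are added. Its square is such a product, and it is not equivalent to any translation-invariant Clifford QCA on qudits of prime dimension. The proof lifts a hypothetical decomposition to branched covers of space and computes a sign attached to the branch line in two ways, with opposite results.
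\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lattice gases are among the simplest models of reversible quantum dynamics on a lattice. Each cell is split into components. In one time step the components are carried to nearby cells (propagation), and each cell is then transformed by a unitary (collision). Meyer~\cite{Meyer} and Boghosian and Taylor~\cite{BT} introduced these quantum lattice gas automata (QLGA) to simulate the Dirac and Schr\"odinger equations. A quantum cellular automaton (QCA) is instead defined by axioms: it is any reversible time step under which information travels a bounded distance~\cite{SW}. The structure theory of QCA asks how far the axioms go beyond the examples.

\subsection{Lattice gases and their products}

Schumacher and Werner~\cite{SW} proposed that every QCA has a two-layer block structure, and Arrighi, Nesme, and Werner~\cite{ANW} found a counterexample. Shakeel and Love~\cite{SL} then gave a local condition that is necessary and sufficient for a QCA to be a QLGA, and asked for a classification of the automata that violate it.

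The examples in~\cite{SL} that violate the condition are made of controlled-NOT gates. After cells are grouped, each is a product of a few lattice gases. Later work has therefore concentrated on a broader question. Call a QCA \emph{trivial} if, after ancillas are added, it is a finite product of propagation steps (shifts) and layers of local gates. Is every QCA trivial?

The answer is yes in one dimension, by Gross, Nesme, Vogts, and Werner~\cite{GNVW}, and in two dimensions, by Freedman and Hastings~\cite{FH}. In three dimensions Haah, Fidkowski, and Hastings~\cite{HFH} proposed a counterexample. Unconditional proofs of nontriviality appeared only in 2026. Yang~\cite{Yang} treated chiral Clifford QCA on qudits of odd prime dimension, and Kwan, Long, and Haah~\cite{KLH} treated the automaton of~\cite{HFH}. Both proofs analyze a two-dimensional boundary algebra, the first through the index of~\cite{GNVW} and the second through anyons and the classification of planar fermionic QCA.

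\subsection{Four dimensions}

Four dimensions require a different kind of example, because all translation-invariant Clifford QCA on qudits of prime dimension are trivial there~\cite{HaahClifford}. Field theory suggests one. It predicts an invertible phase in four space dimensions whose response is the Stiefel--Whitney number $w_2w_3$~\cite{Kapustin}. The boundary of this phase carries a $\Z_2$ gauge theory in which both the point charges and the flux loops are fermionic~\cite{Thorngren,JF,FHHloops}. Chen and Hsin~\cite{CH} constructed an associated QCA, and further constructions were given in~\cite{FHHspt,Sun}. These automata are expected to be nontrivial, on the physical ground that the boundary theory is anomalous. To our knowledge, no QCA with finite-dimensional cells in a dimension above three has been proved nontrivial against arbitrary gates and ancillas.

The main result of this paper, Theorem~\ref{thm:main}, is such a proof in dimension four. We write down an algebra $\cA$ of local operators in three dimensions, modelled on the gauge theory just described. Two copies of $\cA$ form an ordinary lattice of qubits. Our automaton stacks these lattices along a fourth direction and moves one copy of $\cA$ from each layer to the next. We prove that it has order exactly two modulo trivial QCA.

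The argument runs as follows. If the automaton were trivial, $\cA$ would become a lattice of independent cells after ancillas are added. Lift these cells to a cover of space branched along a line. Away from the line the deck group only permutes cells. What remains is a spin chain with a symmetry of finite order, and for a double cover this symmetry has an anomaly index $\pm1$. Comparing fourfold covers branched along a U-shaped and a Y-shaped graph shows that the index is $+1$. On the other hand, the twisted traces of the deck transformation carry an action of the quaternions, and this forces the index to be $-1$.

Several ingredients come from earlier work. The construction of a QCA from an invertible subalgebra is Haah's~\cite{HaahISA}, and the hopping operators in $\cA$ are those of Bravyi and Kitaev~\cite{BK}. Pulling local data back along covers is the idea of Hastings' torus trick~\cite{Hastings,FH}. Permutations of copies have been used to build invariants by Sopenko~\cite{Sopenko}, by Jones, Sopenko, and Thorngren~\cite{JST}, and by Yang~\cite{Yang}. The anomaly index is due to Else and Nayak~\cite{EN} (see also~\cite{KS}), and its interpretation as a Frobenius--Schur indicator is known~\cite{Seifnashri,FBC}. A categorical counterpart of our theorem was proved by Johnson-Freyd and Reutter~\cite{JFR} with a Klein bottle invariant.

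Section~\ref{sec:spin} fixes the definitions. In Section~\ref{sec:main} we construct the automaton and prove the main theorem. Section~\ref{sec:ex} examines two closely related algebras that give trivial automata, and Section~\ref{sec:concl} lists what remains open. The cochain identities and the properties of the anomaly index are proved in the appendices.

\section{Spin systems and trivial automata}\label{sec:spin}

We work in the Heisenberg picture of~\cite{SW}. Unlike~\cite{SL}, we do not require a quiescent state. All algebras are unital complex $*$-algebras, all homomorphisms preserve adjoints, and infinite tensor products are algebraic. We write $\Ad u$ for the map $x\mapsto uxu^*$.

\begin{defn}
A \emph{net} on $\Z^n$ is an algebra generated by finite-dimensional subalgebras, one for each point of $\Z^n$, which commute when the points are more than a fixed distance apart. An element is \emph{supported} in $D\subset\Z^n$ if it is generated by the subalgebras at the points of $D$. A \emph{local isomorphism} of nets is an isomorphism which, together with its inverse, enlarges supports by at most a fixed distance.
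\end{defn}

\begin{defn}
A \emph{spin system} is a net $\bigotimes_{x\in\Z^n}\mathrm{End}(W_x)$ with $1\le\dim W_x<\infty$. The factors are its \emph{cells}, and their dimensions need not be bounded. A \emph{QCA} is a local automorphism of a spin system.
\end{defn}

A \emph{shift} is a QCA which, for some factorization of every cell into matrix algebras (its \emph{components}), maps each component onto a component. A \emph{layer} is a product of maps $\Ad u$, where the unitaries $u$ (the \emph{gates}) have disjoint supports of bounded diameter. A \emph{circuit} is a finite product of layers. Thus a QLGA is the product of a translation-invariant shift and a layer of identical single-cell gates.

\begin{defn}
A QCA $\beta$ is \emph{trivial} if, for some spin system of ancillas, $\beta\otimes\id$ is a finite product of shifts and layers. No translation invariance is required of the ancillas or of the factors.
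\end{defn}

We use four standard facts (see~\cite{ANW2,FH,FHHgroup}).
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The circuits form a normal subgroup. Indeed, a conjugate of a layer is a product of commuting gates of bounded diameter, and these can be sorted into finitely many layers.
\item\label{F2} A product of shifts and layers equals $\Lambda\sigma$ with $\Lambda$ a circuit and $\sigma$ a shift. Indeed, up to single-cell gates every shift permutes the factors of one fixed factorization into components of prime dimension.
\item\label{F3} $\beta\otimes\beta^{-1}$ is a circuit. It equals $(\beta\otimes\id)\,s\,(\beta\otimes\id)^{-1}s$, where the layer $s$ exchanges the two copies.
\item\label{F4} A QCA that is the identity on all but finitely many cells equals $\Ad u$ for a unitary $u$ supported on the remaining cells, because it preserves the matrix algebra that they generate.
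\end{enumerate}

\section{A QCA that is not a product of lattice gases}\label{sec:main}

\subsection{The algebra}\label{sec:algebra}

Let $K_0$ be the barycentric subdivision of the cubical lattice in $\RR^3$, and give the barycenter of each $k$-dimensional face the \emph{color} $k$. We also need covers of $K_0$. Call a simplicial complex $K$ \emph{admissible} if every triangle lies in exactly two tetrahedra, and $K$ is equipped with a simplicial map to $K_0$ that is injective on each simplex and has fibers of bounded size. We pull back the colors, and order the vertices of each simplex by color. Thus $01$ denotes an edge with colors $0$ and $1$, and so on.

Cochains have coefficients in $\Z_2$ and are identified with their supports. We write $C^k_c$ for the finitely supported $k$-cochains, $\cup$ for the cup product, and $gh$ for the pointwise product. The sum of a finitely supported $3$-cochain over all tetrahedra is denoted by $\int$; it vanishes on $\delta C^2_c$. Let $\tilde b$ be the integer cochain with values $0,1$ that lifts $b$. For a $2$-cocycle $B$ and $1$-cochains $g,h$ define, modulo $2$,
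\begin{align}
\kappa(B,h)&=\tfrac12\big(\widetilde{B+\delta h}-\tilde B-\delta\tilde h\big),\qquad \Sq B=\tfrac12\,\delta\tilde B,\nonumber\\
c(B;g,h)&=\int B\cup(gh)+g\cup\kappa(B+\delta g,h).\label{eq:c}
\end{align}
Only tetrahedra that contain both an edge of $g$ and an edge of $h$ contribute to~\eqref{eq:c}. Hence $c$ is defined as soon as one of $g,h$ is finitely supported. For a vertex $v$ and an arbitrary $1$-cochain $y$ put
\begin{align*}
f_v(B)&=\int v\cup\Sq B+B\cup v\cup\delta v,\\
\eta(B,y;g,g')&=c(B;g,y+g+g')+c(B;y,g').
\end{align*}

\begin{lemma}\label{lem:cochain}
The following identities hold.
\begin{enumerate}[label=(\roman*)]
\item\label{co1} If at most one of $g,h,k$ has infinite support, then
\[c(B;g,h)+c(B;g+h,k)=c(B+\delta g;h,k)+c(B;g,h+k).\]
\item\label{co2} For $g,g',h,h'\in C^1_c$,
\begin{align*}
c(B;g,h)+c(B+\delta y;g',h')={}&\eta(B,y;g,g')+\eta(B+\delta g,y+g+g';h,h')\\
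&+\eta(B,y;g+h,g'+h').
\end{align*}
\item\label{co3} For $g\in C^1_c$, $\;c(B;g,\delta v)+c(B;\delta v,g)=f_v(B+\delta g)+f_v(B)$. Also $c(B;\delta v,\delta v)=0$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:cochain}.

Take anticommuting self-adjoint unitaries $\gamma_v$, one for each vertex, and a variable $1$-cochain $a$ whose values commute with everything. For an edge $e=uv$ with $u<v$ set
\[A_e=i\gamma_u\gamma_v(-1)^{a(e)}.\]
These are self-adjoint unitaries. Two of them anticommute if the edges share exactly one vertex, and commute otherwise. Let $\cF$ be the algebra they generate. The ordered products $A_\lambda$ over finite sets of edges $\lambda$ form a basis of $\cF$. On a triangle $t=uvw$ with $u<v<w$,
\begin{equation}\label{eq:flux}
A_{uv}A_{vw}A_{uw}=i(-1)^{B(t)},\qquad B=\delta a.
\end{equation}
So every function $F(B)$ of finitely many values of the \emph{flux} $B$ is a central element of $\cF$.

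\begin{defn}
The algebra $\cA(K)=\bigoplus_{g\in C^1_c}X_g\cF$ is the twisted crossed product of $\cF$ by unitaries $X_g$ satisfying
\begin{equation}\label{eq:rel}
X_gA_e=(-1)^{g(e)}A_eX_g,\qquad X_hX_g=X_{g+h}(-1)^{c(B;g,h)}.
\end{equation}
We write $\cA=\cA(K_0)$.
\end{defn}

Here $F(B)X_g=X_gF(B+\delta g)$, so associativity is Lemma~\ref{lem:cochain}\ref{co1}. Each $X_g$ is a product of the $X_e$ with $e\in g$ and a function of the flux near $g$. The generators $A_e,X_e$ commute with $A_{e'},X_{e'}$ unless some tetrahedron meets both $e$ and $e'$. Assigning each edge to a lattice point near its image in $\RR^3$, by a translation-invariant rule, makes $\cA(K)$ a net on $\Z^3$.

The relations are local and use only the colors. Therefore a color-preserving isomorphism between parts of two admissible complexes identifies the operators supported well inside those parts. In particular, deck transformations act on $\cA(K)$.

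By Lemma~\ref{lem:cochain}\ref{co3}, the \emph{parity}
\[P_v=X_{\delta v}(-1)^{f_v(B)}\]
is a self-adjoint unitary that commutes with all $X_g$ and with the flux, and hence with all other parities. It anticommutes with $A_e$ if $v\in e$ and commutes with it otherwise.

\begin{prop}\label{prop:invertible}
For every admissible $K$, the net $\cA(K)\otimes\cA(K)$ is locally isomorphic to a spin system with two qubits for each edge of $K$.
\end{prop}

\begin{proof}
For $e=uv$ put
\[Y_e=-A_e\otimes A_e,\qquad E_e=A_e\otimes P_uP_v.\]
The $Y_e$ are commuting self-adjoint unitaries, so we may write $Y_e=(-1)^{y(e)}$. If $B$ is the flux of the first copy, then by~\eqref{eq:flux} the flux of the second is $B+\delta y$. The $E_e$ obey the same relations among themselves as the $A_e$, including~\eqref{eq:flux}, and they commute with $B$ and $y$. Define
\[Z_{g,g'}=(X_g\otimes X_{g'})(-1)^{\eta(B,y;g,g')}.\]
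Conjugation by $X_g\otimes X_{g'}$ changes $y$ by $g+g'$, so Lemma~\ref{lem:cochain}\ref{co2} gives $Z_{h,h'}Z_{g,g'}=Z_{g+h,g'+h'}$. Conjugation by $Z_{g,g'}$ multiplies $E_e$ by $(-1)^{g(e)}$ and $Y_e$ by $(-1)^{g(e)+g'(e)}$.

Choose a total order on the edges. Let $\hat E_e$ be the product of $E_e$ with all $Z_{e',e'}$ such that $e'<e$ and $e'$ shares a vertex with $e$. The $\hat E_e$ commute with one another. The pairs $(\hat E_e,Z_{e,e})$ and $(Y_e,Z_{0,e})$ are therefore the Pauli operators of independent qubits, supported near $e$.

From these qubits we recover, in turn, $E_e$, the flux $B$, the operators $X_e\otimes1$ and $1\otimes X_e$, the parities $1\otimes P_v$, and finally $A_e\otimes1$ and $1\otimes A_e$. Each step uses only nearby qubits.
\end{proof}

\subsection{The automaton}

For $K_0$ we order the edges lexicographically by their midpoints, so that Proposition~\ref{prop:invertible} respects translations. There are $56$ edges per unit cube. Consider the spin system on $\Z^4=\Z^3\times\Z$ with $112$ qubits per cell, and identify the layer $x_4=m$ with $\cA\otimes\cA$. Call its two factors $\cA_m$ and $\cA'_m$.

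\begin{defn}
The QCA $\alpha$ carries each $\cA_m$ identically onto $\cA_{m+1}$ and fixes each $\cA'_m$ pointwise.
\end{defn}

This automaton is translation invariant. It has the form of a propagation step with one moving and one resting component, except that these components are not given cell by cell.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{main1} There is no spin system $\cM$ on $\Z^3$ such that $\cA\otimes\cM$ is locally isomorphic to a spin system.
\item\label{main2} The QCA $\alpha$ is not trivial. In particular it is not a finite product of QLGA, even after cells are grouped and ancillas are added.
\item\label{main3} The QCA $\alpha^2$ is trivial.
\end{enumerate}
\end{thm}

We record two consequences before turning to the proof. The \emph{range} of a shift is its largest displacement, and the range of a layer is the largest diameter of a gate.

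\begin{cor}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Modulo ancillas and trivial QCA, $\alpha$ is not equal to any translation-invariant Clifford QCA on qudits of prime dimension.
\item Let $L$ be large. If the automaton induced by $\alpha$ on the torus $(\Z/L)^4$ is written, with ancillas, as a product of shifts and layers, then the ranges of the factors add up to at least $L/4$.
\end{enumerate}
\end{cor}

\begin{proof}
By Haah's classification~\cite{HaahClifford}, every translation-invariant Clifford QCA on $\Z^4$ with qudits of prime dimension is a product of Clifford circuits and shifts, after cells are grouped and ancillas are added. This gives (i). For (ii), factors of total range less than $L/4$ lift to periodic shifts and layers on $\Z^4$. Their product acts on each cell as $\alpha\otimes\id$ does, which contradicts the theorem.
\end{proof}

The substance of the theorem is part~\ref{main1}. The next three subsections prepare its proof.

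\subsection{The index of a symmetry supported on a line}

The \emph{height} of a point of $\RR^3$ is its third coordinate. A QCA $\beta$ on $\Z^3$ is \emph{tubular} if it is the identity on all cells outside a set $\Omega\times\Z$ with $\Omega\subset\Z^2$ finite. It then restricts to a QCA of the one-dimensional chain formed by this tube. We use the following result of~\cite{GNVW}, which allows the dimension to vary from cell to cell: there is a homomorphism from the QCA of a chain to the positive rationals whose kernel consists of the circuits. In particular, a tubular QCA of finite order is a circuit with gates in the tube.

Suppose that $\beta$ is tubular and $\beta^n=\id$. An \emph{upper truncation} $\beta_+$ is a tubular QCA that equals $\beta$ on all sufficiently high cells and the identity on all sufficiently low cells. A \emph{lower truncation} $\beta_-$ is defined in the opposite way. Both exist, since we can delete gates. By~\ref{F4}, $\beta_\pm^n=\Ad u_\pm$ for unitaries $u_\pm$. Since $\beta_\pm$ commutes with its own powers,
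\[\beta_\pm(u_\pm)=\omega^\pm_n(\beta)\,u_\pm\]
for some $n$th roots of unity $\omega_n^\pm(\beta)$. This is the index of~\cite{EN} for a cyclic group.

A factorization $\cS=\cC\otimes\cD$ of a net into commuting subalgebras is \emph{local} if every element is a sum of products $cd$, with $c\in\cC$ and $d\in\cD$ supported within a fixed distance of its support. The map $s_\cC$ on $\cS\otimes\cS$ that exchanges the two copies of $\cC$ and fixes both copies of $\cD$ is then a local automorphism.

\begin{lemma}\label{lem:index}
Let $\beta$ be a tubular QCA of a spin system $\cS$, with $\beta^n=\id$.
\begin{enumerate}[label=(\roman*)]
\item\label{in1} The numbers $\omega_n^\pm(\beta)$ do not depend on the truncations. They are invariant under local isomorphisms and multiplicative under tensor products, and $\omega_n^\pm(\beta^{-1})=\omega_n^\pm(\beta)$. The number $\omega_n^+(\beta)$ is determined by the action of $\beta$ above any given height, and $\omega_n^-(\beta)$ by its action below any given height.
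\item\label{in2} $\omega_n^+(\beta)\,\omega_n^-(\beta)=1$.
\item\label{in3} Let $n=2$. Suppose that $\cS=\cC\otimes\cD$ is a local factorization, that $\cC$ is supported in a tube, and that $\beta$ acts only on $\cC$. Then $\omega_4^\pm\big(s_\cC\circ(\id\otimes\beta)\big)=\omega_2^\pm(\beta)$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:index}.

\subsection{Branched covers}\label{sec:covers}

Throughout this subsection we assume, contrary to Theorem~\ref{thm:main}\ref{main1}, that
\begin{equation}\label{eq:hyp}
\cA\otimes\cM=\bigotimes_{x\in\Z^3}N_x.
\end{equation}
Here $\cM$ is a spin system, each $N_x$ is a matrix algebra supported within distance $\ell$ of $x$, and every element supported at $x$ is generated by the $N_y$ with $|y-x|\le\ell$. Fix $r=100(\ell+1)$.

Let $\Gamma$ be a possibly infinite $1$-cycle with integer weights on the edges of the cubical lattice. The linking number with $\Gamma$ defines a regular $\Z$-cover $\hat U$ of $\RR^3\setminus\Gamma$, possibly disconnected. Let $T$ be the generator of $\Z$. Divide $\hat U$ by $T^4$ and complete the quotient over $\Gamma$ to a branched cover~\cite{Fox}. Since $\Gamma$ is a full subcomplex of $K_0$, the result is a simplicial complex $K_\Gamma$. No triangle lies in $\Gamma$, so $K_\Gamma$ is admissible. It need not be a manifold.

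Attach a copy of the cell of $\cM$ at $x\in\Z^3$ to every vertex of $K_\Gamma$ over $x$. Let $\cE_\Gamma$ be the tensor product of $\cA(K_\Gamma)$ with these cells. The deck transformation $T$ acts on $\cE_\Gamma$.

We modify this action by a phase rotation, which will make the twisted traces of Section~\ref{sec:traces} nonzero. For a real function $\theta$ on the vertices let
\[D[\theta]=\prod_v\Ad\exp\!\Big(i\pi\theta(v)\,\frac{1-P_v}{2}\Big).\]
This local automorphism is additive in $\theta$ and depends only on $\theta$ modulo $2$. Every edge has two ends, so $D[1]=\id$. Choose signs $\epsilon=\pm1$ on the vertices of $K_0$, pull them back to $K_\Gamma$, and set
\[\tau=T\circ D[\epsilon/4].\]
Then $\tau^4=D[\epsilon]=\id$. Also choose an integer function $\nu$ on the vertices of $\hat U$ with $\nu(T\hat v)=\nu(\hat v)+1$.

We now lift the cells $N_x$. Let $x\in\Z^3$ be more than $r$ away from $\Gamma$, and let $\hat x\in\hat U$ lie over $x$. The ball of radius $r$ about $x$ lifts to a ball about $\hat x$, which projects isomorphically into $K_\Gamma$. This carries $N_x$ to a subalgebra of $\cE_\Gamma$, and $\nu$ to a function $\nu_{\hat x}$ on the vertices of the projected ball. Let $N_{\hat x}$ be the image of that subalgebra under $D[\epsilon\nu_{\hat x}/4]$. Since $\nu_{T\hat x}=\nu_{\hat x}\circ T^{-1}+1$,
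\[\tau(N_{\hat x})=N_{T\hat x}.\]
As $\tau^4=\id$, the algebra $N_{\hat x}$ depends only on the image of $\hat x$ in $K_\Gamma$. We obtain four matrix algebras over $x$, permuted cyclically by $\tau$.

These algebras commute with one another. Indeed, two of them either lie far apart in $K_\Gamma$, or can be defined from lifts $\hat x,\hat y$ in a common ball. In the second case they are the images of $N_x$ and $N_y$ under one homomorphism. Working in a single ball also shows that they generate every operator supported more than $2r$ away from $\Gamma$.

Let $\cN_\Gamma$ be the algebra they generate, and let $\cC_\Gamma$ be its commutant in $\cE_\Gamma$. An element $b\in\cE_\Gamma$ commutes with all the $N_{\hat x}$ except finitely many near its support. If $m_{ij}$ are matrix units for the product of these, then
\begin{equation}\label{eq:expand}
b=\sum_{i,j}b_{ij}m_{ij},\qquad b_{ij}=\sum_k m_{ki}\,b\,m_{jk}\in\cC_\Gamma.
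\end{equation}
So $\cE_\Gamma=\cC_\Gamma\otimes\cN_\Gamma$ is a local factorization, and $\tau$ preserves both factors. By Proposition~\ref{prop:invertible}, adding a second copy of $\cA(K_\Gamma)$ gives a spin system
\[\cS_\Gamma=\cC_\Gamma\otimes\cN_\Gamma\otimes\cA(K_\Gamma).\]
On it we define
\[\tau_\Gamma=\tau|_{\cC_\Gamma}\otimes\id\otimes\id.\]
This is a QCA with $\tau_\Gamma^4=\id$. The cells far from $\Gamma$ lie in the last two factors, so $\tau_\Gamma$ fixes them and $\cC_\Gamma$ is supported near $\Gamma$.

By~\eqref{eq:expand}, the action of $\tau_\Gamma$ on a cell is determined by the cover, $\nu$, $\epsilon$, and the order on the edges, all within a distance $r'$ of that cell. The distance $r'$ depends only on $\ell$.

The case of interest is $\Gamma_o$, the vertical axis oriented upward with weight $2$, and $\epsilon=1$. Then $K_{\Gamma_o}$ has two components, exchanged by $T$. Each is the double cover $K'$ of $\RR^3$ branched along the axis, with deck involution $R=T^2$. We mark the algebras of one component with a prime, so that $\cE'=\cC'\otimes\cN'$ and $\cS'=\cE'\otimes\cA(K')$. Put
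\begin{equation}\label{eq:rho}
\rho=\tau^2=R\circ D[1/2]\quad\text{on }\cE',\qquad
\hat\rho=\rho|_{\cC'}\otimes\id\otimes\id\quad\text{on }\cS'.
\end{equation}

\begin{prop}\label{prop:plus}
Under assumption~\eqref{eq:hyp}, $\omega_2^-(\hat\rho)=+1$.
\end{prop}

\begin{proof}
Let $p=(-L,0)$ and $q=(L,0)$, with $L$ much larger than $r'$. Let $\Gamma_p$ and $\Gamma_q$ be the upward vertical lines over these points, with weight $1$. Write $\tau_p,\tau_q,\tau_o$ for the QCA of $\Gamma_p,\Gamma_q,\Gamma_o$, all with $\epsilon=1$. We compare two further cycles.
\begin{enumerate}[label=(\alph*)]
\item $\Gamma_Y$ comes up the vertical axis to the origin with weight $2$. There it splits into two strands of weight $1$, which run horizontally to $p$ and $q$ and then upward. We take $\epsilon=1$.
\item $\Gamma_U$ comes down the line over $q$ to height zero, runs horizontally to $p$, and goes upward, with weight $1$. We take $\epsilon=-1$ on the half-space $x_1>0$, and $\epsilon=1$ elsewhere.
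\end{enumerate}
Their QCA $\tau_Y$ and $\tau_U$ are tubular.

Around a vertical half-line the cover is determined, up to isomorphism, by the linking number of a meridian. Take disjoint wide tubes around the three ends of $\Gamma_Y$. In them we copy $\nu$ and the order on the edges from $\Gamma_p$, $\Gamma_q$, and $\Gamma_o$; elsewhere we choose them arbitrarily. Apart from cells on which they act trivially, $\tau_Y$ then coincides with $\tau_p\otimes\tau_q$ at large positive heights and with $\tau_o$ at large negative heights.

We treat the end of $\Gamma_U$ over $p$ in the same way. At the end over $q$ the linking number is $-1$. The cover there is that of $\Gamma_q$ with $T$ replaced by $T^{-1}$, so we copy $-\nu$ in place of $\nu$. Since $\epsilon=-1$ there, the product $\epsilon\nu$ and hence the algebras $N_{\hat x}$ are unchanged, while $\tau$ becomes $T^{-1}D[-1/4]=\tau^{-1}$. Thus $\tau_U$ coincides with $\tau_p\otimes\tau_q^{-1}$ at large positive heights. At large negative heights it is the identity.

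Lemma~\ref{lem:index}\ref{in1} and~\ref{in2} now give
\[\omega_4^-(\tau_o)^{-1}=\omega_4^+(\tau_Y)=\omega_4^+(\tau_p)\,\omega_4^+(\tau_q)=\omega_4^+(\tau_U)=\omega_4^-(\tau_U)^{-1}=1.\]
Finally, identify the algebras of the second component of $K_{\Gamma_o}$ with those of the first, by $\tau$ on $\cE'$ and by $T$ on the added copy of $\cA(K')$. Then $\tau_o$ becomes $s_{\cC'}\circ(\id\otimes\hat\rho)$, and Lemma~\ref{lem:index}\ref{in3} gives $\omega_2^-(\hat\rho)=\omega_4^-(\tau_o)=1$.
\end{proof}

\subsection{Twisted traces}\label{sec:traces}

Assumption~\eqref{eq:hyp} is not used in this subsection. For an automorphism $\beta$ of an algebra $\cB$ define the vector space
\[H(\beta)=\cB\big/\operatorname{span}\{\beta(b)x-xb:\ b,x\in\cB\},\]
and write $[x]$ for the class of $x$. Its dual is the space of $\beta$-twisted traces. It suffices to let $b$ range over a set that generates $\cB$ as an algebra. For a unitary $w$ the relation says that $[x]$ is invariant under the \emph{twisted conjugation} $x\mapsto\beta(w)xw^*$.

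\begin{lemma}\label{lem:H}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{H1} $H(\beta\otimes\beta')\cong H(\beta)\otimes H(\beta')$, and $H(\Ad w\circ\beta)\cong H(\beta)$.
\item\label{H2} If an involution $\beta$ of a tensor product of matrix algebras fixes some factors pointwise and exchanges the others in pairs, then $\dim H(\beta)=1$.
\item\label{H3} If a tubular QCA $\beta$ has truncations $\beta_\pm$, then $H(\beta)\cong H(\beta_-)\otimes H(\beta_+)$.
\item\label{H4} If $\beta^2=\Ad u$ and $\beta(u)=\omega u$ with $\omega=\pm1$, then $J[x]=[x^*u]$ defines an antilinear map of $H(\beta)$ with $J^2=\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{H1} For the first statement, use the generators $b\otimes1$ and $1\otimes b'$. The second isomorphism is induced by $x\mapsto wx$.

\ref{H2} For a fixed factor, or for an exchanged pair, the space $H$ is spanned by $[1]$. This class is nonzero, as the functionals $x\mapsto\operatorname{tr}x$ and $x\otimes x'\mapsto\operatorname{tr}(xx')$ show. Apply~\ref{H1} and pass to the direct limit.

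\ref{H3} On two copies of the spin system let $s$ exchange the cells of positive height. Then $s(\beta_-\otimes\beta_+)s$ and $\beta\otimes\id$ agree on all but finitely many cells. Apply~\ref{F4}, \ref{H1}, and~\ref{H2}.

\ref{H4} The map is well defined because $[b^*x^*u]=[x^*u\,\beta^{-1}(b^*)]=[x^*\beta(b^*)u]$. Moreover $J^2[x]=[u^*xu]=\omega[\beta(u^*)xu]=\omega[x]$.
\end{proof}

We now compute with the automorphism $\rho=R\circ D[1/2]$ of $\cA(K')$. It acts by
\begin{equation}\label{eq:rhoaction}
\rho(X_g)=X_{Rg},\quad \rho(P_v)=P_{Rv},\quad \rho(F(B))=F(RB),\quad \rho(A_{e})=-P_{Ru}P_{Rv}A_{Re},
\end{equation}
where $e=uv$. Let $v_j$ be the axis vertex at height $j/2$; its color is $j$ modulo $2$. Let $e_j$ be the edge joining $v_j$ to $v_{j+1}$. These are the only simplices fixed by $R$. We abbreviate $P_j=P_{v_j}$ and $X_j=X_{e_j}$.

If $g$ has no edge of colors $23$, then~\eqref{eq:c} reduces to
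\begin{equation}\label{eq:csimple}
c(B;g,g')=\sum_{\text{tetrahedra}}g(01)\;\kappa(B+\delta g,g')(123).
\end{equation}
This vanishes if $g$ has no edge of colors $01$, or if every edge of $g'$ has a vertex of color $0$. In particular the $X_j$ are commuting self-adjoint unitaries.

\begin{prop}\label{prop:quat}
Let $\cB$ be a net containing $\cA(K')$ as a tensor factor. Let $\beta$ be an automorphism of $\cB$ that agrees with $\rho$ on all elements of $\cA(K')$ supported below some height. For each $x\in\cB$ the classes
\[\zeta[x]=[P_jx],\qquad \xi[x]=[X_{4j}x]\]
are independent of $j$ when $j$ is sufficiently negative. They define linear maps of $H(\beta)$, and
\[\zeta^2=\xi^2=-1,\qquad\zeta\xi=-\xi\zeta.\]
\end{prop}

\begin{proof}
All indices below are so negative that $\beta$ agrees with $\rho$ on the operators involved. We repeatedly use
\begin{equation}\label{eq:move}
[yx]=[\rho(w)\,y\,w^*x]\qquad\text{if $x$ commutes with the unitary $w$}.
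\end{equation}

\emph{Step 1: relations along an edge.} Take $w=A_{e_j}$, so that $\rho(w)=-P_jP_{j+1}w$. The choices $y=P_j$, $y=1$, and $y=P_jX_j$ give
\begin{equation}\label{eq:A}
[P_jx]=[P_{j+1}x],\qquad [P_jP_{j+1}x]=-[x],\qquad [P_jX_jx]=-[X_jP_{j+1}x],
\end{equation}
whenever $x$ commutes with $A_{e_j}$.

\emph{Step 2: relations at a vertex.} Put $v=v_j$, $e=e_{j-1}$, and $e'=e_j$. Let $h$ consist of one edge from each $R$-orbit of the other edges at $v$, so that
\begin{equation}\label{eq:h}
h+Rh=\delta v+e+e'.
\end{equation}
Suppose that $x$ commutes with $X_h$ and with the flux through every triangle in the closed star of $v$. We claim that
\begin{equation}\label{eq:B}
[X_{j-1}P_jX_jx]=[x],\qquad [X_{j-1}x]=-[P_jX_jx].
\end{equation}

First let $g'$ be $R$-invariant, and apply~\eqref{eq:move} to $y=X_{g'}P_vF(B)$ with $w=(-1)^{B(t)}$ for a triangle $t$ in the star. This multiplies $F$ by $(-1)^{B(t)+B(Rt)+\delta g'(t)}$. Hence the class $[X_{g'}P_vF(B)x]$ depends only on the values of $F$ at those cocycles that satisfy
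\begin{equation}\label{eq:locus}
B+RB=\delta g'\quad\text{on the closed star of }v.
\end{equation}
We now apply~\eqref{eq:move} with $w=X_h$ and $y=X_g$, where $g=0$ or $g=e$. Put $g'=g+e+e'$.

Suppose that $v$ has color $0$. By~\eqref{eq:csimple}, $c$ vanishes on cochains made of edges at $v$. So
\[X_{Rh}X_gX_h^*=X_{g'}X_{\delta v}=X_{g'}P_v(-1)^{f_v(B)},\]
and in this case
\[f_v(B)=\tfrac12\sum_{\text{tetrahedra at }v}\big(\tilde B_{123}-\tilde B_{023}+\tilde B_{013}-\tilde B_{012}\big).\]
We evaluate this under~\eqref{eq:locus}. A triangle containing $v$ occurs twice with the same sign. These triangles therefore contribute the sum of $B+RB=\delta g'$ over their $R$-orbits. That sum is even, since each axis edge lies in eight orbits of triangles.

The triangles of colors $123$ form the link of $v$, a sphere with poles $v_{j-1}$ and $v_{j+1}$, and on them $B=RB$. Choose a simple edge path from pole to pole in the quotient of the link by $R$. Its two lifts $\lambda$ and $R\lambda$ bound a disc $\Delta$ that contains one triangle from each orbit. The link thus contributes $B(\Delta)$. The boundary of the cone $v*\Delta$ is $\Delta+v*\lambda+v*R\lambda$, so
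\[f_v(B)=B(\Delta)=(B+RB)(v*\lambda)=\delta g'(v*\lambda)=g'(e)+g'(e').\]
This is $0$ for $g=0$ and $1$ for $g=e$, which proves~\eqref{eq:B} for color $0$.

Suppose that $v$ has color $1$. Then $h$ consists of edges of colors $12$ and $13$, and $f_v=0$. Equation~\eqref{eq:csimple} gives $X_h^2=1$ and
\[X_{Rh}X_h^*=X_eX_{e'}P_v,\qquad X_{Rh}X_eX_h^*=X_{e'}P_v(-1)^{c(B+\delta h;\,e,\,Rh)}.\]
The first equation gives the first relation in~\eqref{eq:B}. By~\eqref{eq:k3}, the exponent in the second is the sum of
\[(B+\delta h)\,\delta Rh+\kappa(0,Rh)\]
over the triangles $t=vzz'$ of colors $123$. The edges $zz'$ of these triangles form the link of $e$, a circle on which $R$ acts freely. On these triangles $\delta h=\delta Rh$ by~\eqref{eq:h}, and $B=RB$ by~\eqref{eq:locus}. So the first term cancels between $t$ and $Rt$. For the second term, the definition of $\kappa$ gives $\kappa(0,h)(t)=(1+h(vz))\,h(vz')$. Since $Rh=1+h$ on $vz$ and $vz'$,
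\[\kappa(0,Rh)(t)+\kappa(0,Rh)(Rt)=h(vz)+h(vz').\]
Summed over half of the circle, from a vertex $z_0$ to $Rz_0$, this telescopes to $h(vz_0)+(Rh)(vz_0)=1$. This proves~\eqref{eq:B} for color $1$.

\emph{Step 3: the operators.} The hypotheses of Steps 1 and 2 hold when $x$ is supported far above $v_j$. The hypothesis of~\eqref{eq:A} survives multiplication of $x$ by $P_k$ with $k\ne j,j+1$, and by $X_k$ with $k\ne j$. The hypothesis of~\eqref{eq:B} survives multiplication by any $P_k$. It also survives multiplication by $X_k$ with $k\ne j-1,j$, because no tetrahedron then contains both $v_j$ and $e_k$.

By~\eqref{eq:A}, $[P_jx]$ is eventually independent of $j$. The resulting map respects the relations of $H(\beta)$, since $P_j$ eventually commutes with any given $\beta(b)$. Moving two parities next to each other gives $\zeta^2=-1$. Next, \eqref{eq:A} and~\eqref{eq:B} give
\begin{equation}\label{eq:step}
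[X_{j-1}x]=-[P_jX_jx]=-\zeta[X_jx].
\end{equation}
As $(-\zeta)^4=1$, the map $\xi$ is well defined too. For $j\equiv0\pmod4$ and $j\ll k\ll0$,
\[\zeta\xi[x]=[P_jX_jx]=-[X_jP_{j+1}x]=-[X_jP_kx]=-\xi\zeta[x].\]
Finally put $x'=P_jX_jx$, so that $[x']=\zeta\xi[x]$. Equation~\eqref{eq:step} holds for $x'$ at every index up to $j-1$. Hence $\xi[x']=[X_{j-4}x']=(-\zeta)^3[X_{j-1}x']$. The first relation in~\eqref{eq:B} now gives
\[[x]=[X_{j-1}x']=-\zeta\xi[x']=-\zeta\xi\zeta\xi[x]=-\xi^2[x].\qedhere\]
\end{proof}

The reflection $x_3\mapsto-x_3$ lifts to a color-preserving automorphism of $K'$ that commutes with $R$. So Proposition~\ref{prop:quat} also holds with the two ends of the axis exchanged.

\begin{prop}\label{prop:four}
For $\rho$ acting on $\cA(K')$, $\dim H(\rho)=4$.
\end{prop}

\begin{proof}
Grade $\cA(K')$ by the group $Q=C^1_c/\delta C^0_c$, giving $X_g\cF$ the degree $g$. The part of degree zero is the algebra $\cP$ generated by the $A_e$ and the $P_v$. It has a basis of monomials $A_\lambda P_\varphi$, where $\lambda$ and $\varphi$ are finite sets of edges and vertices, and $P_\varphi=\prod_{v\in\varphi}P_v$.

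Homogeneous unitaries span the algebra, and twisted conjugation by one of degree $h$ changes degrees by $h+Rh$. So $H(\rho)$ is a direct sum over the cosets of $(1+R)Q$. The summand for $g$ is the quotient of $X_g\cP$ by the twisted conjugations with unitaries of $R$-invariant degree.

\emph{The degrees that contribute.} The $\rho$-invariant unitary $(-1)^{B(t)+B(Rt)}$ acts on $X_g\cP$ by the sign $(-1)^{\delta g(t)+\delta g(Rt)}$. So the summand vanishes unless $\delta g$ is $R$-invariant. Assume that it is. Since $K'$ is homeomorphic to $\RR^3$, we have $g+Rg=\delta\varphi$ with $\varphi\in C^0_c$. This $\varphi$ is unique, hence $R$-invariant. It is constant along the axis, hence zero there. Thus $\varphi=\psi+R\psi$, and $g+\delta\psi$ is $R$-invariant. In particular every $R$-invariant degree has an $R$-invariant representative.

An invariant cochain has the form $h+Rh$ plus a set of axis edges. By~\eqref{eq:h}, all axis edges are equivalent modulo $(1+R)Q$. Hence $H(\rho)=H_0\oplus H_1$, where the two summands belong to $g=0$ and $g=e_0$ and are distinguished by the parity of the number of axis edges in $g$. The invertible map $\xi$ of Proposition~\ref{prop:quat} exchanges them. It remains to show that $\dim H_0=2$.

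\emph{Degree zero.} The space $H_0$ is the quotient of $\cP$ by the twisted conjugations with monomials and with the $X_g$ for invariant $g$. These permute the lines spanned by basis monomials. By~\eqref{eq:rhoaction}, $A_\mu P_\psi$ acts on the labels by
\[(\lambda,\varphi)\longmapsto(\lambda+\mu+R\mu,\ \varphi+\psi+R\psi+R\,\partial\mu),\]
and $X_g$ acts by the sign $(-1)^{g(\lambda)}$. So $\dim H_0$ is the number of orbits of lines on which the stabilizer acts trivially. Call these orbits good.

In a good orbit $g(\lambda)=0$ for all invariant $g$. This forces $\lambda=\mu+R\mu$, so we may take $\lambda=0$. For every edge $e=uv$, the operator $\rho(A_e)$ commutes with $A_e$. The only case needing a check is when just one end $v$ lies on the axis, and then both $A_{Re}$ and $P_v$ anticommute with $A_e$. So the monomial $M_e=\rho(A_e)A_e$ is $\rho$-invariant. It acts on $P_\varphi$ by the sign $(-1)^{\delta(\varphi+R\varphi)(e)}$. In a good orbit $\varphi+R\varphi$ is therefore constant, hence zero. A suitable $P_\psi$ removes the part of $\varphi$ off the axis, and the $A_{e_j}$ reduce the rest to $\emptyset$ or $\{v_0\}$. So only the orbits of $1$ and $P_0$ can be good. They are distinct, because a move with $R\mu=\mu$ preserves the parity of the number of axis vertices in $\varphi$.

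Both orbits are good. The $X_g$ act trivially on $1$ and $P_0$. A monomial $A_\mu P_\psi$ that stabilizes either line satisfies $R\mu=\mu$ and $\partial\mu=\psi+R\psi$. Then $\partial\mu$ contains no axis vertex, so the axis edges of $\mu$ form a finite cycle in a line, and there are none. Up to a scalar, the monomial is thus a product of operators $M_e$ and of some $P_{\psi'}$ with $R\psi'=\psi'$. All of these are $\rho$-invariant and commute with $P_0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\ref{main1} Assume~\eqref{eq:hyp}, and form the tubular involution $\hat\rho$ of~\eqref{eq:rho}. We show that $\omega_2^-(\hat\rho)=-1$, which contradicts Proposition~\ref{prop:plus}.

Write $\cS'=\cC'\otimes\cD$ with $\cD=\cN'\otimes\cA(K')$. Lemma~\ref{lem:H}\ref{H2} applies to the action of $\rho$ on the ancilla cells of $\cE'$, and also to its action on $\cN'$. Comparing the two factorizations of $\cE'$, Proposition~\ref{prop:four} gives $\dim H(\rho|_{\cC'})=4$. The space $H(\id_\cD)$ is one-dimensional, being a tensor factor of $H(\id_{\cS'})$. So $\dim H(\hat\rho)=4$, and by Lemma~\ref{lem:H}\ref{H3} any truncations satisfy
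\begin{equation}\label{eq:product}
\dim H(\hat\rho_-)\cdot\dim H(\hat\rho_+)=4.
\end{equation}

Add another copy of $\cN'$, and put $\beta_\pm=\hat\rho_\pm\otimes\rho|_{\cN'}$ on $\cS'\otimes\cN'$. Then $H(\beta_\pm)\cong H(\hat\rho_\pm)$. Grouping the new copy with $\cC'$ is a local isomorphism
\[\cS'\otimes\cN'\cong(\cC'\otimes\cN')\otimes\cD=\cE'\otimes\cD,\]
under which $\hat\rho\otimes\rho|_{\cN'}$ becomes $\rho\otimes\id$. On the factor $\cA(K')$ of $\cE'$, therefore, $\beta_-$ agrees with $\rho$ at large negative heights, and $\beta_+$ agrees with $\rho$ at large positive heights.

By Proposition~\ref{prop:quat}, each space $H(\beta_\pm)$ carries two anticommuting invertible operators, so it has even dimension. Equation~\eqref{eq:product} then forces $\dim H(\beta_-)=2$.

We have $\beta_-^2=\Ad u$ and $\beta_-(u)=\omega u$, with $\omega=\omega_2^-(\hat\rho)$. The map $J$ of Lemma~\ref{lem:H}\ref{H4} commutes with $\zeta$ and $\xi$, because $P_j$ and $X_j$ are self-adjoint and eventually commute with any given element. If $\omega=+1$, the vectors fixed by $J$ form a real space of dimension two. On this space $\zeta$ and $\xi$ generate an action of the quaternions. That is impossible, since a module over the quaternions has real dimension divisible by four. Hence $\omega=-1$.

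\ref{main2} Suppose that $\alpha$ is trivial. By~\ref{F2}, $\alpha\otimes\id=\Lambda\sigma$ on the spin system with ancillas. Delete from $\Lambda$ all gates not contained in $\{x_4\le0\}$, and call the resulting QCA $\beta$. For large $m$, it agrees with $\alpha\otimes\id$ on the cells with $x_4\le-m$ and with $\sigma$ on the cells with $x_4\ge m$.

The image under $\beta$ of the first half-space is generated by that half-space and $\cA_{1-m}$. The image of the second is a product of components of $\sigma$, which includes all cells with sufficiently large $x_4$ and none with $x_4\le1-m$. The image of the slab $|x_4|<m$ is the commutant of these two images. Since $\cA$ has trivial center, this commutant is $\cA'_{1-m}\otimes\cM$, where $\cM$ is a product of matrix algebras, each contained in a cell, in finitely many layers.

Forgetting the fourth coordinate, the slab and $\cM$ are spin systems on $\Z^3$. Then $\beta$ restricts to a local isomorphism from a spin system onto $\cA\otimes\cM$, contrary to~\ref{main1}.

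\ref{main3} Let $s$ be the QCA that exchanges $\cA_m$ and $\cA'_m$ for all $m$. Then $\alpha\cdot s\alpha s$ is the unit translation in the fourth direction, which is a shift. Also
\[s\alpha s\otimes\id=(s\otimes s)(\alpha\otimes\id)(s\otimes s),\]
and $s\otimes s$ is a circuit by~\ref{F3}. By~\ref{F1}, $\alpha^2\otimes\id$ is the product of a circuit and a shift.
\end{proof}

The proof of~\ref{main2} shows slightly more. Even with ancillas, no QCA agrees with $\alpha$ for very negative $x_4$ and with a shift for very positive $x_4$.

\section{Examples}\label{sec:ex}

The algebra $\cA$ contains the terms of the commuting Hamiltonian
\[-\sum_t(-1)^{B(t)}-\sum_vP_v.\]
Its point excitations are moved by the $A_e$ and its loop excitations by the $X_g$. The anticommutation of the $A_e$ makes the point charges fermions. The cocycle $c$ was obtained by integrating a representative of the degree-five class $B\cup\Sq B$ over space, and this is the class associated with fermionic loops~\cite{Thorngren,JF,CH}. Removing either feature gives a trivial automaton.

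\subsection{Bosonic loops}

Replace $c$ by $0$ in~\eqref{eq:rel}, and take $P_v=X_{\delta v}$. Multiply each $A_e$ by the $X_{e'}$ on the earlier edges $e'$ adjacent to $e$. As in Proposition~\ref{prop:invertible}, this exhibits a single copy of the algebra as a spin system with one qubit per edge. Moving it from layer to layer is the propagation step of a QLGA.

It is instructive to see where our argument stops. Relations~\eqref{eq:A} and Proposition~\ref{prop:four} are unchanged, but the minus sign in~\eqref{eq:B} disappears. Step 3 then gives $\zeta^2=-1$ and $\xi^2=+1$. Such operators generate the real $2\times2$ matrices, which do act on a real plane. This is consistent with Proposition~\ref{prop:plus}.

\subsection{Bosonic charges}

Keep $c$, but replace $A_e$ by the commuting operators $(-1)^{a(e)}$. Now $a$ itself is an observable. Lemma~\ref{lem:cochain}\ref{co1}, with zero flux and arguments $(a,g,h)$, shows that the operators
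\[X_g(-1)^{c(0;a,g)}\]
multiply without a cocycle. Together with the $A_e$ they again form one qubit per edge. The proof of Proposition~\ref{prop:invertible} uses the same mechanism: two fermionic charges together make a boson, and so the difference $y$ of the two gauge fields is an observable.

\section{Conclusions}\label{sec:concl}

In four dimensions the axioms of a QCA allow dynamics that no finite sequence of propagation steps and local gates can reproduce. We have given an explicit translation-invariant example on qubits, whose class has order two. In the terminology of~\cite{HaahISA}, the algebra $\cA$ is a nonzero element of the three-dimensional Brauer group of invertible subalgebras.

Several questions remain open. We expect $\alpha$ to be equivalent to the $w_2w_3$ automata of~\cite{CH,FHHspt,Sun}, but we have not constructed an equivalence. Our theorem concerns the automorphism $\alpha$ and strictly local gates. It does not decide whether the state that $\alpha$ creates from a product state can be prepared by a circuit, or whether $\alpha$ can be generated by a local Hamiltonian. Finally, there are candidates in higher dimensions, associated with other Stiefel--Whitney numbers~\cite{FHHspt,Sun}. An argument like ours would there have to handle branch loci of dimension greater than one.

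\appendix

\section{Proof of Lemma~\ref{lem:cochain}}\label{app:cochain}

The definition of $\kappa$ and the identity $\widetilde{b+b'}=\tilde b+\tilde b'-2\tilde b\tilde b'$ give, modulo $2$,
\begin{align}
\kappa(B,h)+\kappa(B+\delta h,k)+\kappa(B,h+k)&=\delta(hk),\label{eq:k1}\\
\delta\kappa(B,h)&=\Sq(B+\delta h)+\Sq B,\label{eq:k2}\\
\kappa(B,h)&=B\,\delta h+\kappa(0,h),\label{eq:k3}\\
\kappa(B,h)&=h\cup h\quad\text{if }\delta h=0.\label{eq:k4}
\end{align}

\ref{co1} Add the four integrands. Their first terms sum to $\delta g\cup(hk)$. By~\eqref{eq:k1}, applied at $B+\delta g$, their second terms sum to $g\cup\delta(hk)$. The total is $\delta(g\cup hk)$, and $g\cup hk$ is finitely supported.

\ref{co2} Put $y_1=y+g+g'$ and $y_2=y_1+h+h'$. Add the instances of~\ref{co1} with arguments $(g,h,y_2)$, $(g,y_1,h')$, and $(y,g',h')$. The terms $c(B;g,y_1+h')$ and $c(B;y+g',h')$ each occur twice and cancel. The remaining eight terms form the stated identity.

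\ref{co3} By~\eqref{eq:k4},
\[c(B;g,\delta v)+c(B;\delta v,g)=\int g\cup\delta v\cup\delta v+\delta v\cup\kappa(B,g)=\int\delta g\cup v\cup\delta v+v\cup\delta\kappa(B,g).\]
By~\eqref{eq:k2} this equals $f_v(B+\delta g)+f_v(B)$. Finally,
\[c(B;\delta v,\delta v)=\int\delta\big(B\cup v+v\cup\delta v\cup\delta v\big)=0.\]

\section{Proof of Lemma~\ref{lem:index}}\label{app:index}

Parts~\ref{in1} and~\ref{in2} are standard~\cite{EN,KS}. We include the short proofs, treating upper truncations; lower truncations are handled in the same way.

\ref{in1} By~\ref{F4}, any other upper truncation has the form $\beta'_+=\Ad z\circ\beta_+$. Put $w=z\,\beta_+(z)\cdots\beta_+^{n-1}(z)$ and $\omega=\omega_n^+(\beta)$. Then $(\beta'_+)^n=\Ad(wu_+)$, and
\[\beta'_+(wu_+)=w\,\beta_+^n(z)\,\beta_+(u_+)\,z^*=\omega\,w\,(u_+zu_+^*)\,u_+z^*=\omega\,wu_+.\]
So the index does not depend on the truncation. Conjugates, tensor products, and inverses of truncations are again truncations. For the inverse, $\beta_+^{-n}=\Ad u_+^*$ and $\beta_+^{-1}(u_+^*)=\omega u_+^*$. The last assertion holds because an upper truncation can be chosen with all its gates above any given height.

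\ref{in2} Write $\beta$ as a circuit in the tube, and let $\beta_I$ keep only the gates whose heights lie in the interval $I$. Use the truncations $\beta_{[-m,\infty)}$ and $\beta_{(-\infty,m]}$ with $m$ large. Then $u_+$ is supported near height $-m$, $u_-$ is supported near height $m$, and $\beta_{[-m,m]}^n=\Ad(u_+u_-)$. The map $\beta_{[-m,m]}$ multiplies $u_+u_-$ by $\omega_n^+\omega_n^-$. But $\beta_{[-m,m]}=\Ad w$ for a unitary $w$, and $u_+u_-$ is a scalar multiple of $w^n$, so it is fixed.

\ref{in3} Let $s$ exchange the two copies of the cells in a tube that contains $\cC$. We first compute the index of $s\circ(\id\otimes\beta)$. Take $\beta_+$ with gates in this tube. Let $s_+$ exchange the cells of the tube above a height that lies below all these gates. Then $s_+\circ(\id\otimes\beta_+)$ is an upper truncation, with square $\beta_+\otimes\beta_+$ and fourth power $\Ad(u_+\otimes u_+)$. It multiplies $u_+\otimes u_+$ by $\omega_2^+(\beta)$. Hence
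\[\omega_4^+\big(s\circ(\id\otimes\beta)\big)=\omega_2^+(\beta).\]

Now put $\phi=s_\cC\circ(\id\otimes\beta)$ and $s'=s\,s_\cC$, so that $s'\phi=s\circ(\id\otimes\beta)$. The map $\phi$ acts only on $\cC\otimes\cC$, and $s'$ is a tubular involution that acts only on $\cD\otimes\cD$. On two copies of $\cS\otimes\cS$, exchanging the two copies of $\cC\otimes\cC$ conjugates $s'\phi\otimes\id$ into $s'\otimes\phi$. By~\ref{in1},
\[\omega_4^+(s'\phi)=\omega_4^+(s')\,\omega_4^+(\phi).\]
Since $s'$ is an involution, the definition gives $\omega_4^+(s')=\omega_2^+(s')^2=1$. Therefore $\omega_4^+(\phi)=\omega_2^+(\beta)$.

\begin{thebibliography}{99}

\bibitem{Meyer} D. A. Meyer, ``From quantum cellular automata to quantum lattice gases,'' J. Stat. Phys. \textbf{85}, 551 (1996).

\bibitem{BT} B. M. Boghosian and W. Taylor, ``Quantum lattice-gas models for the many-body Schr\"odinger equation,'' arXiv:quant-ph/9701016.

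\bibitem{SW} B. Schumacher and R. F. Werner, ``Reversible quantum cellular automata,'' arXiv:quant-ph/0405174.

\bibitem{ANW} P. Arrighi, V. Nesme, and R. F. Werner, ``One-dimensional quantum cellular automata over finite, unbounded configurations,'' arXiv:0711.3517.

\bibitem{SL} A. Shakeel and P. J. Love, ``When is a quantum cellular automaton (QCA) a quantum lattice gas automaton (QLGA)?,'' J. Math. Phys. \textbf{54}, 092203 (2013), arXiv:1209.5367.

\bibitem{GNVW} D. Gross, V. Nesme, H. Vogts, and R. F. Werner, ``Index theory of one dimensional quantum walks and cellular automata,'' Commun. Math. Phys. \textbf{310}, 419 (2012).

\bibitem{FH} M. Freedman and M. B. Hastings, ``Classification of quantum cellular automata,'' Commun. Math. Phys. \textbf{376}, 1171 (2020).

\bibitem{HFH} J. Haah, L. Fidkowski, and M. B. Hastings, ``Nontrivial quantum cellular automata in higher dimensions,'' Commun. Math. Phys. \textbf{398}, 469 (2023).

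\bibitem{Yang} B. Yang, ``Three-dimensional quantum cellular automata that are not stably circuits,'' arXiv:2610.40235.

\bibitem{KLH} J. Kwan, D. M. Long, and J. Haah, ``Nontriviality proof of the three-fermion QCA in 3d,'' arXiv:2612.04519; ``Fermionic quantum cellular automata in 2d are trivial,'' arXiv:2609.09317.

\bibitem{HaahClifford} J. Haah, ``Topological phases of unitary dynamics: classification in Clifford category,'' arXiv:2205.09141.

\bibitem{Kapustin} A. Kapustin, ``Symmetry protected topological phases, anomalies, and cobordisms: beyond group cohomology,'' arXiv:1403.1467.

\bibitem{Thorngren} R. Thorngren, ``Framed Wilson operators, fermionic strings, and gravitational anomaly in 4d,'' J. High Energy Phys. \textbf{02}, 152 (2015).

\bibitem{JF} T. Johnson-Freyd, ``(3+1)D topological orders with only a $\Z_2$-charged particle,'' arXiv:2011.11165.

\bibitem{FHHloops} L. Fidkowski, J. Haah, and M. B. Hastings, ``Gravitational anomaly of (3+1)-dimensional $\Z_2$ toric code with fermionic charges and fermionic loop self-statistics,'' Phys. Rev. B \textbf{106}, 165135 (2022).

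\bibitem{CH} Y.-A. Chen and P.-S. Hsin, ``Exactly solvable lattice Hamiltonians and gravitational anomalies,'' SciPost Phys. \textbf{14}, 089 (2023), arXiv:2110.14644.

\bibitem{FHHspt} L. Fidkowski, J. Haah, and M. B. Hastings, ``A QCA for every SPT,'' arXiv:2407.07951.

\bibitem{Sun} M. Sun, Z. Wang, B. Yang, N. Tantivasadakarn, and Y.-A. Chen, ``Non-Clifford quantum cellular automata from invertible topological quantum field theories,'' arXiv:2607.21697.

\bibitem{HaahISA} J. Haah, ``Invertible subalgebras,'' Commun. Math. Phys. \textbf{403}, 661 (2023).

\bibitem{BK} S. B. Bravyi and A. Yu. Kitaev, ``Fermionic quantum computation,'' Ann. Phys. \textbf{298}, 210 (2002).

\bibitem{Hastings} M. B. Hastings, ``Classifying quantum phases with the Kirby torus trick,'' Phys. Rev. B \textbf{88}, 165114 (2013).

\bibitem{Sopenko} N. Sopenko, ``An index for 2d invertible phases of quantum many-body systems,'' arXiv:2410.02059.

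\bibitem{JST} C. Jones, N. Sopenko, and R. Thorngren, ``Quantum cellular automata and invertible phases of matter,'' arXiv:2608.26456.

\bibitem{EN} D. V. Else and C. Nayak, ``Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge,'' Phys. Rev. B \textbf{90}, 235137 (2014).

\bibitem{KS} A. Kapustin and N. Sopenko, ``Anomalous symmetries of quantum spin chains and a generalization of the Lieb-Schultz-Mattis theorem,'' arXiv:2401.02533.

\bibitem{Seifnashri} S. Seifnashri, ``Lieb-Schultz-Mattis anomalies as obstructions to gauging (non-on-site) symmetries,'' arXiv:2308.05151.

\bibitem{FBC} A. Franco-Rubio, A. Bochniak, and J. I. Cirac, ``Symmetry defects and gauging for quantum states with matrix product unitary symmetries,'' arXiv:2502.20257.

\bibitem{JFR} T. Johnson-Freyd and D. Reutter, ``Minimal nondegenerate extensions,'' J. Amer. Math. Soc. \textbf{37}, 81 (2024).

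\bibitem{ANW2} P. Arrighi, V. Nesme, and R. F. Werner, ``Unitarity plus causality implies localizability,'' J. Comput. Syst. Sci. \textbf{77}, 372 (2011).

\bibitem{FHHgroup} M. Freedman, J. Haah, and M. B. Hastings, ``The group structure of quantum cellular automata,'' Commun. Math. Phys. \textbf{389}, 1277 (2022).

\bibitem{Fox} R. H. Fox, ``Covering spaces with singularities,'' in \emph{Algebraic Geometry and Topology: A Symposium in Honor of S. Lefschetz} (Princeton University Press, 1957).

\end{thebibliography}

\end{document}
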